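\documentclass[11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}
\usepackage[shortlabels]{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\bP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\kk}{\mathbf k}
\newcommand{\cO}{\mathcal O}
\newcommand{\cW}{\mathcal W}
\newcommand{\fm}{\mathfrak m}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\res}{\operatorname{res}}

\title{B\"ottcher coordinates and the Manin--Mumford problem for H\'enon maps}
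\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Dujardin and Favre conjectured that if an irreducible curve contains infinitely many periodic points of a plane polynomial automorphism $f$ of positive entropy, then it is the fixed locus of an involution reversing an iterate of $f$. We prove this conjecture. More generally, for a product of such automorphisms with equal dynamical degrees, we classify the subvarieties of any dimension in which periodic points are Zariski dense, and we prove the corresponding Bogomolov statement over $\Qbar$. The proof rests on a bialgebraicity theorem: a monomial in the B\"ottcher coordinates of H\'enon maps can be algebraic along a variety only if two of the maps have conjugate iterates.
\end{abstract}
\maketitle

\section{Introduction}

Let $f$ be a polynomial automorphism of the affine plane $\A^2$ over $\C$, and let $d(f)=\lim(\deg f^n)^{1/n}$ be its dynamical degree. We say that $f$ is of \emph{H\'enon type} if $d(f)>1$, or equivalently, if $f$ has positive entropy. Such a map has a Zariski dense set of periodic points but no periodic algebraic curve. By analogy with the Manin--Mumford conjecture, one might therefore expect every curve to contain only finitely many periodic points. However, symmetries produce proper subvarieties with many periodic points in two ways.
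\begin{enumerate}
\item Suppose that $\sigma$ is a polynomial involution with $\sigma f^N\sigma=f^{-N}$ for some $N\ge1$, and that the fixed locus of $\sigma$ is a curve $C$. We call $C$ an \emph{axis} of $f$. For example, the diagonal is an axis of $(x,y)\mapsto(y,p(y)-x)$. Every point of $C\cap f^{nN}(C)$ with $n\ne0$ is periodic, and $C$ contains infinitely many periodic points \cite[Section 7]{DF}.

\item Suppose that $\sigma$ is a polynomial automorphism such that $\sigma f^N\sigma^{-1}$ equals $g^N$ or $g^{-N}$ for some $N\ge1$. We say that $\sigma$ \emph{intertwines} $f$ and $g$. The periodic points of $(f,g)$ are then Zariski dense in the graph of $\sigma$.
\end{enumerate}

The dynamical Manin--Mumford conjecture of Dujardin and Favre \cite[Conjecture 1]{DF} predicts that the first example accounts for all plane curves with infinitely many periodic points. Our first result confirms it.

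\begin{theorem}
\label{thm:curves}
Let $f$ be a complex polynomial automorphism of $\A^2$ of H\'enon type, and let $C\subset\A^2$ be an irreducible curve. Then $C$ contains infinitely many periodic points of $f$ if and only if $C$ is an axis of $f$.
\end{theorem}

The next consequence was also conjectured in \cite{DF}.

\begin{corollary}
\label{cor:jacobian}
If some curve contains infinitely many periodic points of $f$, then the Jacobian of $f$ is a root of unity.
\end{corollary}

\begin{remark}
In this situation, Dujardin and Favre proved that the Jacobian and all of its Galois conjugates have modulus one, and they obtained Corollary~\ref{cor:jacobian} under an additional transversality assumption. Their method gives a local identification of a stable manifold with an unstable manifold. As explained in the introduction of \cite{DFG}, the remaining difficulty was to extend this identification to a polynomial involution. We know of no later work that does so. Our argument takes place at infinity and does not use invariant manifolds.
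\end{remark}

Theorem~\ref{thm:curves} is the first case of a classification that holds in all dimensions. Let $f_1,\dots,f_m$ be of H\'enon type, and let $F=(f_1,\dots,f_m)$ act coordinatewise on $(\A^2)^m$. We say that a subvariety is \emph{$F$-special} if, for some partition of the factors into blocks, it is a product of one subvariety from each block, of one of the following kinds:
\begin{itemize}
\item a periodic point; or
\item a graph $\{(X,\sigma_2(X),\dots,\sigma_e(X)):X\in S\}$ in a block $\{i_1,\dots,i_e\}$, where $\sigma_j$ intertwines $f_{i_1}$ and $f_{i_j}$, and $S$ is either $\A^2$ or an axis of $f_{i_1}$. We allow $e=1$.
\end{itemize}

\begin{theorem}
\label{thm:products}
Let $f_1,\dots,f_m$ be complex polynomial automorphisms of $\A^2$ of H\'enon type with the same dynamical degree. An irreducible subvariety $V\subset(\A^2)^m$ contains a Zariski dense set of periodic points of $F$ if and only if $V$ is $F$-special.
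\end{theorem}

\begin{remark}
\label{rem:if}
The ``if'' direction follows from the two examples above, so only the converse requires proof. Replacing each $f_i$ by its own iterate does not change the periodic points. Hence the theorem also covers dynamical degrees that have a common power. We do not treat multiplicatively independent degrees.
\end{remark}

The same proof applies to points of small height. For maps defined over $\Qbar$, let $\hat h_F$ be the sum of the canonical heights that Kawaguchi \cite{Kaw} attaches to the $f_i$.

\begin{corollary}
\label{cor:bogomolov}
In the setting of Theorem~\ref{thm:products}, suppose that $F$ and $V$ are defined over $\Qbar$ and that $V$ is not $F$-special. Then there is $\epsilon>0$ such that $\{X\in V(\Qbar):\hat h_F(X)<\epsilon\}$ is not Zariski dense in $V$.
\end{corollary}

These results come from the bialgebraic geometry of B\"ottcher coordinates. For a non-exceptional polynomial in one variable, under a topological hypothesis on its Julia set, Saleh \cite[Theorem 1.1]{Saleh} showed that a set which is algebraic both in the dynamical coordinates and in the B\"ottcher coordinates must be dynamically special. We prove a statement of this kind for H\'enon maps and for monomial relations.

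After conjugation, a map of H\'enon type can be put in a standard form $g$, which we call \emph{H\'enon form}. It then has a B\"ottcher coordinate $\Phi_g$, a series asymptotic to $y$ that satisfies $\Phi_g\circ g=\Phi_g^{d}$ with $d=d(g)$; see Section~\ref{sec:bottcher}. Let $K$ be a function field with a divisorial valuation $\ord$ and completion $\widehat K$. The series $\Phi_g$ converges in $\widehat K$ at every point of
\[
U=\{(x,y)\in K^2:\ \ord y<0\ \text{ and }\ \ord y\le\ord x\}.
\]

\begin{theorem}
\label{thm:bialgebraic}
Let $\kk\subset\C$ be algebraically closed, and let $K$ be a function field over $\kk$ with a divisorial valuation. Let $g_1,\dots,g_\ell$ be maps over $\kk$ in H\'enon form, all of degree $d$, and let $P_1,\dots,P_\ell\in U$. Suppose that
\[
w=\Phi_{g_1}(P_1)^{a_1}\cdots\Phi_{g_\ell}(P_\ell)^{a_\ell}
\]
is algebraic over $K$ for some integers $a_i$, not all zero. Then there are indices $i\ne j$, an integer $N\ge1$ and a polynomial automorphism $\sigma$ over $\kk$ such that
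\[
\sigma g_i^N=g_j^N\sigma\qquad\text{and}\qquad\sigma(P_i)=P_j.
\]
In particular, a single value $\Phi_g(P)$ is always transcendental over $K$.
\end{theorem}

\subsection{Related Manin--Mumford-type results}
Theorem~\ref{thm:products} is the analog for H\'enon maps of the theorem of Ghioca, Nguyen and Ye \cite{GNY} on endomorphisms of $(\bP^1)^n$. When $V$ is the diagonal of $(\A^2)^2$, it concerns two automorphisms with a Zariski dense set of common periodic points, a case studied in \cite{DF}. For polynomial endomorphisms of the plane that extend to $\bP^2$, see \cite{DFR}. For one-parameter families of H\'enon maps, which we do not consider, see \cite{HK}.

\subsection{Functional transcendence of B\"ottcher coordinates}
The transcendence of polynomial B\"ottcher coordinates is due to Becker and Bergweiler \cite{BB}. Bialgebraic curves were studied in \cite{Schmidt,Saleh,SY}. Nguyen \cite{Nguyen} and Xie \cite{Xie} determined when products of values of polynomial B\"ottcher coordinates are algebraic, and the auxiliary polynomial in Claim~\ref{claim:aux} follows their use of Mahler's method. The plan of passing from small points to a relation among B\"ottcher coordinates, and from there to a dynamical relation, goes back to Baker and DeMarco \cite{BD}.

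\subsection{Proof strategy for Theorem~\ref{thm:bialgebraic}}
We adapt the central idea of \cite[Section 7]{Saleh}. There, the functional equation turns one algebraic relation into infinitely many twisted relations. These are assembled into a positive-dimensional family, and the rigidity of torsion cosets and of preperiodic varieties is then applied to the family.

In \cite{Saleh} the twists arise from monodromy, while ours arise from iteration. The functional equation gives
\[
\prod_i\Phi_{g_i}(g_i^n(P_i))^{a_i}=w^{d^n}\qquad\text{for all }n\ge0 .
\]
An auxiliary polynomial places all of these relations in one proper algebraic family over $\Gm$. We then specialize the parameter to roots of unity of order prime to $d$. The resulting fibers are periodic, and a product of H\'enon maps has no periodic hypersurface. This forces the orbit of $(P_1,\dots,P_\ell)$ into a proper invariant subvariety, and we classify such subvarieties directly.

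\subsection{Proof strategy for Theorem~\ref{thm:products}}
Consider first a curve $C\subset\A^2$ with infinitely many periodic points, and a branch of $C$ at infinity. Along this branch there are two B\"ottcher coordinates, one for $f$ and one for $f^{-1}$. A suitable monomial $w$ in them has an expansion
\[
w=\zeta(1+cz^e+\cdots)
\]
in a local parameter $z$, and we must show that $w$ is constant.

The powers $w^{d^n}$ are very well approximated by rational functions $\xi_n$ on $C$, built from the coordinates of $f^{n}$ and $f^{-n}$. The values of $\xi_n$ at periodic points have height bounded independently of $n$. We show that such a bound passes to values at infinity (Proposition~\ref{prop:residue}). This replaces the usual appeal to equidistribution. Applied to $\xi_n$, it gives $h(\zeta)=0$. Applied to $(\zeta^{-d^n}\xi_n-1)/z^e$, it bounds the height of $d^nc$, which is impossible if $c\ne0$. So $w$ is constant, and Theorem~\ref{thm:bialgebraic} produces the involution.

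In higher dimension we replace the branch by a flag of valuations. A coordinate may then stay finite along the first divisor of the flag and acquire a pole later. In that case the same argument makes a single B\"ottcher coordinate algebraic, which Theorem~\ref{thm:bialgebraic} rules out.

\subsection{Notations and conventions}
Throughout, $\kk$ is an algebraically closed subfield of $\C$, and varieties and automorphisms are defined over $\kk$. A \emph{function field} is a finitely generated extension of $\kk$. A \emph{divisorial valuation} is the order of vanishing along a prime divisor on a normal projective model. Equivalently, it is a discrete valuation, trivial on $\kk$, whose residue field has transcendence degree one less. A point of $K^2$ is \emph{constant} if it lies in $\kk^2$. The \emph{Zariski closure} of a set of $K$-points is the smallest closed subset defined over $\kk$ that contains them.

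\subsection{Outline of the paper}
Section~\ref{sec:bottcher} recalls H\'enon maps and their B\"ottcher coordinates. Section~\ref{sec:invariant} classifies invariant subvarieties of products, and Section~\ref{sec:pf-bialgebraic} proves Theorem~\ref{thm:bialgebraic}. Section~\ref{sec:heights} contains the height estimates. The remaining results are proved in Sections~\ref{sec:pf-products} and~\ref{sec:pf-cor}.

\section{H\'enon maps and their B\"ottcher coordinates}
\label{sec:bottcher}

Consider a composition $g$ of finitely many maps
\begin{equation}
\label{eqn:factor}
(x,y)\longmapsto(y,\,p(y)-\delta x),\qquad \deg p\ge2,\quad\delta\ne0,
\end{equation}
and let $d$ be the product of the degrees of the polynomials $p$. Then $g=(A,B)$, where $\deg A<d$ and $B=cy^d+(\text{terms of degree}<d)$ with $c\neq0$. We say that $g$ is in \emph{H\'enon form} if $c=1$. This can always be arranged by conjugating with a homothety. If $g$ is in H\'enon form, then conjugation by a suitable map $(x,y)\mapsto(\lambda y,\lambda x)$ puts $g^{-1}$ in H\'enon form as well.

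We use the following known results. They are stated over $\C$ in the references and descend to $\kk$.

\begin{fact}
\label{fact:henon}
Let $f$ be of H\'enon type.
\begin{enumerate}[(a)]
\item The map $f$ is conjugate to a map in H\'enon form of degree $d(f)$. Every iterate of $f$ has a finite non-empty set of fixed points \cite{FM}.
\item No iterate of $f$ preserves an algebraic curve \cite[Proposition 4.2]{BS}.
\item The map $f$ has infinitely many periodic points \cite{BLS}. By (b), they are Zariski dense.
\item The map $f$ preserves no algebraic foliation of $\A^2$ \cite{Brunella}.
\end{enumerate}
Moreover, every polynomial involution of $\A^2$ is conjugate to a linear one \cite{FM}. Its fixed locus is therefore a point or an irreducible curve.
\end{fact}

We next recall the B\"ottcher coordinate of Hubbard and Oberste-Vorth \cite{HOV}, in its formal version. Let $g$ be in H\'enon form, and put $s=x/y$ and $t=1/y$. There are polynomials $A_1,B_1\in\kk[s,t]$ such that
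\begin{equation}
\label{eqn:chart}
s\circ g=\frac{tA_1}{1+tB_1},\qquad t\circ g=\frac{t^d}{1+tB_1}.
\end{equation}
Hence the product
\[
\Phi_g=\frac1t\prod_{n\ge0}\bigl((1+tB_1)\circ g^n\bigr)^{1/d^{n+1}}
\]
converges $t$-adically. It satisfies
\begin{equation}
\label{eqn:bottcher}
t\,\Phi_g\in1+t\,\kk[s][[t]]\qquad\text{and}\qquad\Phi_g\circ g=\Phi_g^d .
\end{equation}

Let $K$ be a function field with a divisorial valuation $\ord$. On the set $U$ from the introduction we have $\ord s\ge0$ and $\ord t>0$. So $\Phi_g(P)\in\widehat K$ is defined for every $P\in U$.

\begin{lemma}
\label{lem:estimates}
Let $P\in U$, and write $g^n(P)=(x_n,y_n)$. For all $n\ge0$ we have $g^n(P)\in U$ and
\[
\ord y_n=d^n\ord y_0,\qquad \ord\left(\frac{y_n}{\Phi_g(P)^{d^n}}-1\right)\ge d^n,\qquad\ord\left(\frac{y_n}{y_0^{d^n}}-1\right)>0 .
\]
For $n\ge1$ we also have $\ord(x_n/y_n)\ge d^{n-1}$.
\end{lemma}
\begin{proof}
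The invariance of $U$ and the statements about $\ord y_n$ and $\ord(x_n/y_n)$ follow from \eqref{eqn:chart}. Evaluating \eqref{eqn:bottcher} at $g^n(P)$ gives the second estimate. Combining it with its case $n=0$ gives the third.
\end{proof}

\begin{lemma}
\label{lem:escape}
If some coordinate of $P\in K^2$ has a pole, then $g^n(P)\in U$ for all large $n$.
\end{lemma}
\begin{proof}
Apply the factors \eqref{eqn:factor} of $g$ one at a time. Each factor preserves $U$. It also permutes the points without poles, so every point of the resulting sequence has a pole.

Suppose that two consecutive points $(x,y)$ and $(y,y')$ lie outside $U$. Then $\ord x<\ord y<\ord y'$, so the largest pole order strictly decreases at this step. This can happen only finitely many times in a row. Hence the sequence enters $U$.
\end{proof}

\section{Invariant subvarieties of products of H\'enon maps}
\label{sec:invariant}

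In this section, $g_1,\dots,g_\ell$ are of H\'enon type and $G=(g_1,\dots,g_\ell)$. The results below play the role that the theorem of Medvedev and Scanlon \cite{MS} plays for polynomials.

\begin{lemma}
\label{lem:no-hypersurface}
Let $Y\subsetneq(\A^2)^\ell$ be a closed subset with $G(Y)\subset Y$. Then $G(Y)=Y$, and every component of $Y$ has codimension at least $2$.
\end{lemma}
\begin{proof}
The decreasing sequence of closed sets $G^n(Y)$ stabilizes. Since $G$ is an automorphism, this gives $G(Y)=Y$.

Suppose that $Y$ has components of codimension one, and let $H$ be a reduced equation of their union. Then $H\circ G$ is a constant multiple of $H$. We may assume that $H$ involves the first factor. Let $E$ be the span of the constants and of the polynomials $H(\cdot,X')$ for $X'\in\kk^{2\ell-2}$. This space is finite-dimensional, is stable under $g_1^*$, and contains a non-constant polynomial.

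An eigenvector in $E/\kk$ gives a non-constant polynomial $A$ with $A\circ g_1=\lambda A+\mu$. If $p$ is a fixed point of $g_1$, then the curve $\{A=A(p)\}$ is invariant. This contradicts Fact~\ref{fact:henon}(b).
\end{proof}

\begin{proposition}
\label{prop:invariant}
Let $Z\subsetneq(\A^2)^\ell$ be an irreducible subvariety with $G(Z)=Z$, and suppose that no projection $Z\to\A^2$ is constant. Then there are $i\ne j$ and an automorphism $\sigma$ with $\sigma g_i=g_j\sigma$ such that $X_j=\sigma(X_i)$ on $Z$.
\end{proposition}
\begin{proof}
Choose a minimal set of factors onto which $Z$ does not project dominantly, and replace $Z$ by the closure of that projection. By Fact~\ref{fact:henon}(b), we still have $\ell\ge2$. Now $Z$ dominates the product of any $\ell-1$ factors, so Lemma~\ref{lem:no-hypersurface} gives $\dim Z=2\ell-2$.

Consider the projection that forgets the last factor, and let $\widetilde Z\to\A^{2\ell-2}$ be the normalization of its target in $\kk(Z)$. The branch locus of this finite map is invariant under $(g_1,\dots,g_{\ell-1})$. By purity, it is empty or a hypersurface. It is therefore empty, by Lemma~\ref{lem:no-hypersurface}. Since affine space is simply connected, the projection is birational.

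Thus $X_\ell=\Sigma(X_1,\dots,X_{\ell-1})$ on $Z$ for a rational map $\Sigma$ to $\A^2$. The polar locus of $\Sigma$ is also invariant and of pure codimension one, so $\Sigma$ is polynomial. The same argument applies to every factor. It follows that $\Sigma$ is an automorphism in each of its variables when the others are held fixed. If $\ell=2$, we are done.

Suppose that $\ell\ge3$. Choose fixed points $p_j$ of $g_j$ for $2\le j\le\ell-1$, and put $p=(p_2,\dots,p_{\ell-1})$. Let $e$ be an eigenvector of $Dg_2(p_2)$, with eigenvalue $\lambda$. Writing $D_2$ for the derivative in $X_2$, define a polynomial vector field $\theta$ on $\A^2$ by
\[
\theta\bigl(\Sigma(X,p)\bigr)=D_2\Sigma(X,p)\,e .
\]
It vanishes nowhere. Differentiating the identity $g_\ell\circ\Sigma=\Sigma\circ(g_1,\dots,g_{\ell-1})$ in $X_2$ gives $Dg_\ell\cdot\theta=\lambda\,\theta\circ g_\ell$. So $g_\ell$ preserves the foliation defined by $\theta$, which contradicts Fact~\ref{fact:henon}(d).
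\end{proof}

\section{Proof of Theorem \ref{thm:bialgebraic}}
\label{sec:pf-bialgebraic}

After replacing $K$ by $K(w)\subset\widehat K$, we may assume that $w\in K$. If $w$ is a root of unity, we multiply the $a_i$ by its order and assume that $w=1$. Put $G=(g_1,\dots,g_\ell)$ and $P=(P_1,\dots,P_\ell)$. We begin by finding one algebraic relation that holds along the whole orbit.

\begin{claim}
\label{claim:aux}
There is a non-zero polynomial $H\in\kk[X_1,\dots,X_\ell,W]$, where $X_i=(x_i,y_i)$, such that $H(G^n(P),w^{d^n})=0$ for all $n\ge1$. If $w=1$, we can choose $H$ independent of $W$.
\end{claim}
\begin{proof}
Let $R=\kk[[s_1,t_1,\dots,s_\ell,t_\ell]]$, with maximal ideal $\fm$. We regard $x_i=s_i/t_i$, $y_i=1/t_i$ and $\cW=\prod_i\Phi_{g_i}^{a_i}$ as elements of its fraction field. Put $\tau=(t_1\cdots t_\ell)^{\max|a_i|}$. By \eqref{eqn:bottcher}, we have $\tau^LH(X,\cW)\in R$ whenever $\deg H\le L$.

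For $n\ge1$, Lemma~\ref{lem:estimates} shows that the values of $s_i$ and $t_i$ at $G^n(P)$ have order at least $d^{n-1}$. We can therefore evaluate $R$ at $G^n(P)$. Elements of $\fm^T$ take values of order at least $Td^{n-1}$, and $\tau$ takes a value of order $C_1d^n$ for a constant $C_1$. By the functional equation, $\cW$ takes the value $w^{d^n}$.

We also need an upper bound. Realize $\ord$ on a normal projective model of $K$, and choose an effective divisor $D$ that bounds the poles of $w$ and of the coordinates of $P$. If $\deg H\le L$, then the poles of
\[
\eta_n=H(G^n(P),w^{d^n})
\]
are bounded by $Ld^nD$. Taking degrees with respect to an ample class, we obtain a constant $C_2$, independent of $H$, $L$ and $n$, such that
\begin{equation}
\label{eqn:liouville}
\eta_n\ne0\quad\Longrightarrow\quad\ord\eta_n\le C_2Ld^n .
\end{equation}

Fix an integer $\kappa>d(C_1+C_2)$, and put $T=\kappa L$. The polynomials of degree at most $L$ in $2\ell+1$ variables form a space of dimension at least $L^{2\ell+1}/(2\ell+1)!$, while $\dim R/\fm^T\le T^{2\ell}$. So for large $L$ there is $H\ne0$ of degree at most $L$ with $\tau^LH(X,\cW)\in\fm^T$. Then
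\[
\ord\eta_n\ge Td^{n-1}-C_1Ld^n>C_2Ld^n,
\]
and \eqref{eqn:liouville} gives $\eta_n=0$.

Now suppose that $w=1$. The series $\Theta=\tau(\cW-1)\in R$ is non-zero, because some $a_i$ is non-zero, and it vanishes at every $G^n(P)$. Moreover, $\dim R/((\Theta)+\fm^T)=O(T^{2\ell-1})$. So for large $L$ there is a non-zero polynomial $H$ of degree at most $L$ in the $2\ell$ variables $X$ with $\tau^LH\in(\Theta)+\fm^T$. The same estimate gives $\eta_n=0$.
\end{proof}

When $w\ne1$, the claim gives a family of relations parametrized by $W$. We remove the parameter by specializing it to roots of unity.

\begin{claim}
\label{claim:not-dense}
There is a proper closed subset of $(\A^2)^\ell$ that contains $G^n(P)$ for all large $n$.
\end{claim}
\begin{proof}
For $w=1$ this is part of Claim~\ref{claim:aux}. So assume that $w$ is not a root of unity. Let $Z\subset(\A^2)^\ell\times\Gm$ be the Zariski closure of the points $(G^n(P),w^{d^n})$ with $n\ge1$. By Claim~\ref{claim:aux} it is a proper subset, and $(X,W)\mapsto(G(X),W^d)$ maps it into itself.

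Let $\zeta$ be a root of unity of order prime to $d$, so that $\zeta^{d^N}=\zeta$ for some $N\ge1$. The fiber $Z_\zeta$ then satisfies $G^N(Z_\zeta)\subset Z_\zeta$. For all but finitely many $\zeta$ this fiber is a proper subset of $(\A^2)^\ell$, and so it has dimension at most $2\ell-2$ by Lemma~\ref{lem:no-hypersurface}. There are infinitely many such $\zeta$. Hence every component of $Z$ that dominates $\Gm$ has dimension at most $2\ell-1$.

The other components lie over finitely many points of $\Gm$. Since the elements $w^{d^n}$ are pairwise distinct, these components contain only finitely many of our points. Projecting the dominating components to $(\A^2)^\ell$ proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bialgebraic}]
Let $Y$ be the Zariski closure of $\{G^n(P):n\ge n_0\}$, where $n_0$ is large enough that $Y$ is a proper subset. Lemma~\ref{lem:no-hypersurface} gives $G(Y)=Y$, so $P$ lies in $Y$. Let $Z$ be a component of $Y$ that contains $P$. It is invariant under some iterate $G^N$. No projection of $Z$ is constant, because each $P_i$ has a pole. The theorem now follows from Proposition~\ref{prop:invariant} applied to $G^N$. For $\ell=1$ there are no indices $i\ne j$, so $w$ cannot be algebraic.
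\end{proof}

\section{Heights of values at infinity}
\label{sec:heights}

From now on, $\kk$ is the algebraic closure in $\C$ of a finitely generated field $k_0$. We use the heights of Moriwaki, which are the usual Weil heights when $\kk=\Qbar$.

\begin{fact}[\cite{Moriwaki}]
\label{fact:heights}
Each finite extension of $k_0$ carries a measure on a set of absolute values, compatibly with further finite extensions, with the following properties. The product formula holds. The archimedean absolute values come from embeddings into $\C$ and have finite total mass. Finally, the height
\[
h(a_0:\dots:a_n)=\int\log\max_i|a_i|_v\,dv
\]
has the Northcott property: a finite extension of $k_0$ contains only finitely many elements of bounded height.
\end{fact}

For $a\in\kk^n$ we write $h(a)=h(1:a)$. The height of a polynomial is the projective height of its coefficients. For $a,b\in\kk$ we have $h(ab)\le h(a)+h(b)$, $h(a+b)\le h(a)+h(b)+O(1)$ and $h(a^n)=|n|h(a)$.

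We also use Gelfond's inequality \cite[Lemma 1.6.11]{BG}. At an archimedean place, it says that the sup norm of the coefficients of a product of polynomials is the product of the norms, up to a factor $2^{\pm\delta}$. Here $\delta$ is the sum of the partial degrees of the product. At the other places the norm is multiplicative.

Let $F=(f_1,\dots,f_m)$, where the $f_i$ are of H\'enon type and have the same dynamical degree $d$.

\begin{definition}
\label{def:small}
An irreducible subvariety $V\subset(\A^2)^m$ is \emph{small} if there are a constant $C$ and a sequence $(v_j)$ in $V(\kk)$ such that every proper closed subset of $V$ contains $v_j$ for only finitely many $j$, and
\[
\limsup_{j\to\infty}h(F^n(v_j))\le C\qquad\text{for all }n\in\Z .
\]
For $\xi\in\kk(V)$ we then put $h^*(\xi)=\limsup_jh(\xi(v_j))$.
\end{definition}

The function $h^*$ satisfies the same inequalities for sums, products and powers as $h$. Smallness is preserved by polynomial changes of coordinates in each factor and by projection to a set of factors. A small point is periodic, by the Northcott property.

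\begin{lemma}
\label{lem:periodic-small}
If periodic points of $F$ are Zariski dense in $V$, then $V$ is small.
\end{lemma}
\begin{proof}
Since $\kk$ is countable, we can choose a sequence of periodic points that eventually leaves every proper closed subset of $V$. So it suffices to show that the periodic points of a map in H\'enon form have bounded height.

Along a periodic orbit, the successive coordinates produced by the factors \eqref{eqn:factor} form a periodic sequence $(z_j)$ with $p_j(z_j)=z_{j+1}+\delta_jz_{j-1}$. Fix an absolute value $v$, and consider an index at which $|z_j|_v$ is maximal. Since $\deg p_j\ge2$, this equation bounds $|z_j|_v$ by the maximum of $1$ and of the absolute values of finitely many fixed elements of $\kk$, times a constant factor if $v$ is archimedean. Integrating over $v$ bounds the height.
\end{proof}

The next lemma is a weak form of Zhang's inequality \cite{Zhang} for hypersurfaces; compare also \cite{AD}. We include a proof because we need it for the heights of Fact~\ref{fact:heights}.

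\begin{lemma}
\label{lem:hypersurface}
Let $Q\in\kk[Z_1,\dots,Z_e]$ be irreducible, with partial degrees $\delta_1,\dots,\delta_e$. Suppose that the points satisfying $h(Z_i)\le\eta_i$ for all $i$ are Zariski dense in $\{Q=0\}$. Then
\[
h(Q)\le c\sum_i\delta_i(\eta_i+1),
\]
where $c$ depends only on $e$ and on the height.
\end{lemma}
\begin{proof}
We discard the variables that do not occur in $Q$. Put $N=\prod\delta_i$ and $\delta=\sum\delta_i$. Let $E$ be the space of polynomials of degree less than $2\delta_i$ in each $Z_i$, so that $\dim E=2^eN$. Let $I\subset E$ be the subspace of multiples of $Q$. It has dimension $N$, with basis $QZ^{\mathbf a}$ for $0\le a_i<\delta_i$.

Let $h_2(I)$ be the height of the Pl\"ucker vector of $I$, computed with the Euclidean norm at archimedean places. A subspace and its annihilator have the same height, and this height is at most the sum of the heights of the vectors in any basis \cite[Section 2.8]{BG}. Both facts use only the product formula. The annihilator of $I$ is spanned by the evaluations at the given points. Each evaluation has height at most $2\sum\delta_i\eta_i+O(\delta)$. Therefore
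\[
h_2(I)\le2^eN\Bigl(2\sum_i\delta_i\eta_i+O(\delta)\Bigr).
\]

On the other hand, at a non-archimedean place, multiplication by $Q$ scales all norms by $\|Q\|_v$. At an archimedean place, Gelfond's inequality shows that all of its singular values are at least $\exp(-O(\delta))\|Q\|_v$. Taking the $N$-th exterior power gives $h_2(I)\ge N(h(Q)-O(\delta))$. The lemma follows by comparing the two bounds.
\end{proof}

\subsection{A flag of valuations at infinity}
\label{subsec:flag}
Suppose that each $f_i$ is in H\'enon form and that $V$ is small of dimension $r\ge1$. Put $K=\kk(V)$, and let $X_i\in K^2$ be the $i$-th projection. Choose maps $\lambda_i(x,y)=(c_iy,c_ix)$ such that $\lambda_if_i^{-1}\lambda_i^{-1}$ is in H\'enon form. We call the $2m$ pairs
\[
(f_i,X_i)\qquad\text{and}\qquad(\lambda_if_i^{-1}\lambda_i^{-1},\lambda_i(X_i))
\]
the \emph{marked points} of $V$. Up to scalars, their second coordinates are the $2m$ coordinate functions on $V$. Since $V$ is small, there is a constant $C_0$ such that, for every marked point $(g,P)$ and every $n\ge0$,
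\begin{equation}
\label{eqn:bounded}
\text{both coordinates of }g^n(P)\text{ satisfy }h^*\le C_0 .
\end{equation}

\begin{construction}
\label{cons:flag}
Let $V_\infty$ be a component of the part at infinity of the closure of $V$ in $\bP^{2m}$. It has dimension $r-1$. Let $\ord_1$ be the valuation of a prime divisor above $V_\infty$ in the normalization. Its residue field $K_1$ is finite over $\kk(V_\infty)$.

Choose a marked point $(g_1,P_1)$ whose second coordinate $y_1$ has the largest pole at $\ord_1$. The ratios of the coordinate functions to $y_1$ generate $\kk(V_\infty)$. So we can choose marked points $(g_2,P_2),\dots,(g_r,P_r)$, with second coordinates $y_2,\dots,y_r$, such that the residues $z_i$ of $y_i/y_1$ form a transcendence basis of $K_1$. All of $y_1,\dots,y_r$ then have the largest pole. Hence $P_1,\dots,P_r$ lie in the set $U$ for $\ord_1$.

Let $\ord_2$ be the normalized valuation of $K_1$ given by an extension of the $z_2$-adic valuation of $\kk(z_2,\dots,z_r)$. Its residue field $K_2$ is finite over $\kk(z_3,\dots,z_r)$. Continuing in this way, and writing $K_0=K$, we obtain divisorial valuations $\ord_l$ on $K_{l-1}$ with residue fields $K_l$, where $K_r=\kk$.

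Let $\cO_l\subset K$ be the ring of elements that can be reduced successively to $K_1,\dots,K_l$, with $\cO_0=K$. Then $\cO_r$ is the ring of the composite valuation $\nu\colon K^\times\to\Z^r$, where $\Z^r$ is ordered lexicographically. The units of $\cO_l$ are the elements for which the first $l$ entries of $\nu$ vanish. We write $\res\colon\cO_r\to\kk$ for the residue map.
\end{construction}

By construction, $\nu(y_1),\dots,\nu(y_r)$ are linearly independent. Let $y_{i,n}$ be the second coordinate of $g_i^n(P_i)$. Lemma~\ref{lem:estimates} shows that $y_{i,n}/y_i^{d^n}$ reduces to $1$ in $K_1$, and so
\begin{equation}
\label{eqn:values}
\nu(y_{i,n})=d^n\nu(y_i)\qquad\text{for }1\le i\le r .
\end{equation}

The following proposition is the main result of this section. Its model is the fact that the leading coefficient of a polynomial is bounded by its Mahler measure.

\begin{proposition}
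\label{prop:residue}
There is a constant $C$ such that $h(\res\xi)\le C(h^*(\xi)+1)$ for all $\xi\in\cO_r$.
\end{proposition}
\begin{proof}
Fix $\xi$ and $n$. By \eqref{eqn:values}, the functions $y_{1,n},\dots,y_{r,n}$ are algebraically independent. Let $L$ be the field that they generate over $\kk$, and put $\mu=[K:L(\xi)]$. Let $Q\in\kk[Y_1,\dots,Y_r,T]$ be the irreducible polynomial with $Q(y_{1,n},\dots,y_{r,n},\xi)=0$.

We first bound the degrees of $Q$. We have $\mu\deg_TQ=[K:L]$. If $Y_i$ occurs in $Q$, then $\mu\deg_{Y_i}Q$ is the degree of $K$ over the field generated by $\xi$ and the $y_{j,n}$ with $j\ne i$. Each $y_{j,n}$ is a polynomial of degree at most $d^n$ on $V$. So B\'ezout's theorem gives
\begin{equation}
\label{eqn:degrees}
\mu\deg_TQ\le(\deg V)\,d^{nr},\qquad\mu\deg_{Y_i}Q\le C_\xi\,d^{n(r-1)},
\end{equation}
where $C_\xi$ does not depend on $n$.

The images of the points $v_j$ with $j$ large are Zariski dense in $\{Q=0\}$. By Lemma~\ref{lem:hypersurface} and \eqref{eqn:bounded},
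\begin{equation}
\label{eqn:upper}
h(Q)\le c\,(h^*(\xi)+2)\deg_TQ+c\,(C_0+2)\sum_i\deg_{Y_i}Q .
\end{equation}

We now bound $h(Q)$ from below. Write $Q=\sum Q_{\mathbf a}(T)Y^{\mathbf a}$. Distinct monomials in the $y_{i,n}$ have distinct valuations. Among the exponents with $Q_{\mathbf a}\ne0$, choose the one whose monomial has least valuation. Dividing $Q(y_{1,n},\dots,y_{r,n},T)$ by that monomial gives a polynomial $\widetilde Q(T)$ with integral coefficients and with reduction $Q_{\mathbf a}$.

Let $M$ be the minimal polynomial of $\xi$ over the henselization of $L$. All of its roots have residue $\res\xi\in\kk$, and it divides $\widetilde Q$. Hence $(T-\res\xi)^{\deg M}$ divides $Q_{\mathbf a}$. By \eqref{eqn:values}, the group $\nu(L^\times)$ has index at least $d^{nr}$ in $\nu(K^\times)$. Therefore
\[
\deg M\ge[\nu(L(\xi)^\times):\nu(L^\times)]\ge d^{nr}/\mu .
\]
Applying Gelfond's inequality to the linear factors of $Q_{\mathbf a}$, we get
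\begin{equation}
\label{eqn:lower}
h(Q)\ge h(Q_{\mathbf a})\ge\frac{d^{nr}}{\mu}\,h(\res\xi)-c'\deg_TQ,
\end{equation}
where $c'$ depends only on the height.

Finally, combine \eqref{eqn:upper} and \eqref{eqn:lower}, multiply by $\mu d^{-nr}$, and apply \eqref{eqn:degrees}. This yields
\[
h(\res\xi)\le(\deg V)\bigl(c\,(h^*(\xi)+2)+c'\bigr)+O_\xi(d^{-n}).
\]
Letting $n\to\infty$ completes the proof.
\end{proof}

\section{Proof of Theorem \ref{thm:products}}
\label{sec:pf-products}

We keep the notation of Subsection~\ref{subsec:flag}. Two pairs $(g,P)$ and $(g',P')$ are called \emph{related} if there are an automorphism $\sigma$ over $\kk$ and an integer $N\ge1$ with
\[
\sigma g^N=g'^N\sigma\qquad\text{and}\qquad\sigma(P)=P'.
\]
This is an equivalence relation, and $(g,P)$ is related to $(g,g^n(P))$ for every $n$. Our first step is to show that every non-constant marked point has a pole somewhere along the flag.

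\begin{proposition}
\label{prop:pole}
If $(g,P)$ is a marked point with $P\in\cO_r^2$, then $P$ is constant.
\end{proposition}
\begin{proof}
Put $q=\res P$. By \eqref{eqn:bounded} and Proposition~\ref{prop:residue}, the points $g^n(q)=\res g^n(P)$ have bounded height. So $q$ is periodic. Choose $N\ge1$ such that $g^N(q)=q$ and such that the matrix $A=Dg^N(q)$ has no root of unity other than $1$ as an eigenvalue.

Suppose that $\Delta=g^N(P)-P$ is non-zero. Let $\theta$ be a coordinate of $\Delta$ of least valuation, and put $c=\res(\Delta/\theta)\ne0$. For each $j\ge0$ we can write
\[
g^{jN}(X')-g^{jN}(X)=M_j(X,X')\,(X'-X),
\]
where $M_j$ is a matrix of polynomials with $M_j(q,q)=A^j$. Take $X=P$ and $X'=g^N(P)$, and sum over $j<n$. We find that $(g^{nN}(P)-P)/\theta$ lies in $\cO_r^2$ and has residue
\[
c_n=(1+A+\dots+A^{n-1})\,c .
\]

By \eqref{eqn:bounded} and Proposition~\ref{prop:residue}, the vectors $c_n$ have bounded height. They lie over a fixed finite extension of $k_0$, so two of them coincide. But $c_{n+e}-c_n=A^n(1+A+\dots+A^{e-1})c$, and the matrix in this formula is invertible for all $e\ge1$ by the choice of $N$. This is a contradiction.

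Hence $g^N(P)=P$. Since $g^N$ has finitely many fixed points, $P$ is constant.
\end{proof}

The next proposition turns smallness into a relation among B\"ottcher coordinates and then applies Theorem~\ref{thm:bialgebraic}.

\begin{proposition}
\label{prop:relation}
Let $(g_1,P_1),\dots,(g_r,P_r)$ be as in Construction~\ref{cons:flag}, and let $(g_0,P_0)$ be another marked point, with $P_0$ non-constant. Then two of these $r+1$ marked points are related.
\end{proposition}
\begin{proof}
By Proposition~\ref{prop:pole}, there is an index $1\le l\le r$ such that $P_0\in\cO_{l-1}^2$ and the reduction of $P_0$ to $K_{l-1}$ has a pole at $\ord_l$. We denote reduction to $K_{l-1}$ by a bar. By Lemma~\ref{lem:escape}, we may replace $P_0$ by a forward iterate and assume that $\overline{P_0}$ lies in the set $U$ for $\ord_l$. Let $y_{0,n}$ be the second coordinate of $g_0^n(P_0)$, and put $y_0=y_{0,0}$. Each $y_{0,n}$ is a unit of $\cO_{l-1}$.

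The vectors $\nu(y_1),\dots,\nu(y_r)$ span $\mathbb Q^r$. So there are integers $a_0\ne0$ and $a_1,\dots,a_r$ with $\nu(y_0^{a_0}\cdots y_r^{a_r})=0$. Put
\[
\xi_n=y_{0,n}^{a_0}\,y_{1,n}^{a_1}\cdots y_{r,n}^{a_r}\qquad\text{and}\qquad\rho=y_1^{a_1}\cdots y_r^{a_r}.
\]
By \eqref{eqn:bounded}, $h^*(\xi_n)$ is bounded independently of $n$. Since $\nu(\rho)=-a_0\nu(y_0)$, the element $\rho$ is a unit of $\cO_{l-1}$. By \eqref{eqn:values}, so is each $\xi_n$.

Define an element $w$ of the completion of $K_{l-1}$ at $\ord_l$ by
\[
w=\prod_{i=0}^r\Phi_{g_i}(P_i)^{a_i}\quad\text{if }l=1,\qquad\qquad w=\Phi_{g_0}(\overline{P_0})^{a_0}\,\overline\rho\quad\text{if }l>1 .
\]
When $l>1$, the product $y_{1,n}^{a_1}\cdots y_{r,n}^{a_r}$ reduces to $\overline\rho^{\,d^n}$, because each $y_{i,n}/y_i^{d^n}$ reduces to $1$ in $K_1$. So in both cases Lemma~\ref{lem:estimates} gives
\begin{equation}
\label{eqn:approx}
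\ord_l\bigl(\overline{\xi_n}/w^{d^n}-1\bigr)\ge d^n\qquad\text{for all }n\ge0 .
\end{equation}

\begin{claim}
\label{claim:constant}
The element $w$ belongs to $\kk$.
\end{claim}
\begin{proof}
The completion of $K_{l-1}$ has residue field $K_l$, so successive reduction to $K_l,\dots,K_r=\kk$ makes sense on it. We write $\res$ for this map too. Since $\nu(\xi_0)=0$, the case $n=0$ of \eqref{eqn:approx} shows that $\zeta=\res w$ is defined and non-zero. Write $w=\zeta(1+\epsilon)$, where $\res\epsilon=0$.

By \eqref{eqn:approx}, we have $\xi_n\in\cO_r$ and $\res\xi_n=\zeta^{d^n}$. Proposition~\ref{prop:residue} shows that $d^nh(\zeta)$ is bounded. Hence $h(\zeta)=0$.

Suppose that $\epsilon\ne0$. Choose a unit $\theta$ of $\cO_{l-1}$ with $\ord_l(\epsilon/\overline\theta-1)>0$, and consider
\[
\xi_n'=\frac{\zeta^{-d^n}\xi_n-1}{\theta}\in\cO_{l-1}.
\]
Since $h(\zeta)=0$, the numbers $h^*(\xi_n')$ are bounded. If $d^n>\ord_l\epsilon$, then \eqref{eqn:approx} shows that $\xi_n'$ has the same reduction to $K_l$ as
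\[
\frac{(1+\epsilon)^{d^n}-1}{\epsilon}=d^n+\binom{d^n}{2}\epsilon+\cdots .
\]
Therefore $\xi_n'\in\cO_r$ and $\res\xi_n'=d^n$. By Proposition~\ref{prop:residue}, the integers $d^n$ have bounded height. This contradicts the Northcott property, so $\epsilon=0$.
\end{proof}

If $l>1$, the claim gives $\Phi_{g_0}(\overline{P_0})^{a_0}\in K_{l-1}$. This contradicts the last assertion of Theorem~\ref{thm:bialgebraic}, applied over $K_{l-1}$. So $l=1$. The claim then says that $\prod_i\Phi_{g_i}(P_i)^{a_i}$ is constant, and Theorem~\ref{thm:bialgebraic} shows that two of the marked points are related.
\end{proof}

We can now classify small subvarieties.

\begin{theorem}
\label{thm:small}
Every small subvariety $V\subset(\A^2)^m$ is $F$-special.
\end{theorem}
\begin{proof}
We may assume that each $f_i$ is in H\'enon form. We argue by induction on $m$, the case $m=0$ being trivial.

If some $X_i$ is constant, then it is a small point and hence periodic. We remove that factor and apply the inductive hypothesis. Suppose next that marked points coming from two different factors $i$ and $j$ are related. Then $X_j=\sigma(X_i)$ on $V$, where $\sigma$ intertwines $f_i$ and $f_j$. So $V$ is a graph over its projection away from the $j$-th factor. That projection is special by induction, and therefore so is $V$. From now on, we assume that neither situation occurs.

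Let $J$ be the set of indices $i$ for which the two marked points of the $i$-th factor are related. For $i\in J$ there are $\sigma$ and $N$ with
\[
\sigma f_i^N=f_i^{-N}\sigma\qquad\text{and}\qquad\sigma(X_i)=X_i .
\]
Then $\sigma^2$ commutes with $f_i^N$, so it fixes every point $f_i^{nN}(X_i)$. Since $X_i$ is non-constant, these points are Zariski dense in $\A^2$ by Fact~\ref{fact:henon}(b). Hence $\sigma^2=\mathrm{id}$. Also $\sigma\ne\mathrm{id}$, because $f_i$ has infinite order. The fixed locus of $\sigma$ contains the non-constant point $X_i$, so it is an axis $S_i$ of $f_i$.

Put $S_i=\A^2$ for $i\notin J$. Then $V$ is contained in the $F$-special variety $S_1\times\dots\times S_m$. The dimension of this variety is $M=2m-|J|$, which is also the number of equivalence classes of marked points.

Suppose that $r=\dim V$ is less than $M$. The marked points $(g_1,P_1),\dots,(g_r,P_r)$ of Construction~\ref{cons:flag} lie in distinct classes. Indeed, their second coordinates are algebraically independent, while the two coordinates of $X_i$ are algebraically dependent for $i\in J$. Since $r<M$, we can choose a marked point $(g_0,P_0)$ in yet another class. This contradicts Proposition~\ref{prop:relation}. Hence $r=M$ and $V=S_1\times\dots\times S_m$.
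\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:products}]
By Remark~\ref{rem:if}, it remains to prove the ``only if'' direction. Let $\kk$ be the algebraic closure of a finitely generated field over which $F$ and $V$ are defined. Every periodic point of $F$ is defined over $\kk$, since each iterate of $F$ has finitely many fixed points. If these points are Zariski dense in $V$, then $V$ is small by Lemma~\ref{lem:periodic-small}. It is therefore $F$-special by Theorem~\ref{thm:small}.
\end{proof}

\section{Proofs of Theorem \ref{thm:curves} and Corollaries \ref{cor:jacobian} and \ref{cor:bogomolov}}
\label{sec:pf-cor}

\begin{proof}[Proof of Theorem \ref{thm:curves} and Corollary \ref{cor:jacobian}]
An infinite subset of an irreducible curve is Zariski dense, and the $f$-special curves in $\A^2$ are exactly the axes of $f$. So Theorem~\ref{thm:curves} is the case $m=1$ of Theorem~\ref{thm:products}. If some curve contains infinitely many periodic points, then so does one of its components, and therefore $f$ has an axis. Taking Jacobians in the identity $\sigma f^N\sigma=f^{-N}$ gives $\operatorname{Jac}(f)^{2N}=1$.
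\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:bogomolov}]
By \cite{Kaw}, the canonical height $\hat h_i$ of $f_i$ is non-negative and satisfies
\[
h\le C(\hat h_i+1)\qquad\text{and}\qquad\hat h_i\circ f_i+\hat h_i\circ f_i^{-1}=(d+d^{-1})\,\hat h_i
\]
for some constant $C$. It follows that $\hat h_F(F^n(X))\le(d+d^{-1})^{|n|}\,\hat h_F(X)$ for all $n\in\Z$.

Suppose that the points with $\hat h_F<\epsilon$ are Zariski dense in $V$ for every $\epsilon>0$. We can then choose a sequence $(v_j)$ with $\hat h_F(v_j)\to0$ that eventually leaves every proper closed subset of $V$. For each $n\in\Z$, the inequalities above give $\limsup_jh(F^n(v_j))\le mC$. So $V$ is small, and it is $F$-special by Theorem~\ref{thm:small}. This contradicts our hypothesis.
\end{proof}

\end{document}
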